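\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OD}{\mathsf{OptDyck}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\bal}{\mathsf{bal}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\del}{\mathsf{del}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}

\title{Near-Linear Lower Bounds for Testing Context-Free Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many queries are needed to test membership in a fixed context-free language (CFL) under the Hamming distance. The best lower bound so far is the $\Omega(\sqrt n)$ bound of Alon, Krivelevich, Newman, and Szegedy. Jackman, Palit, and Raskhodnikova asked whether $O(\sqrt n)\cdot\operatorname{poly}(1/\eps)$ queries always suffice, or whether some CFL needs polynomially more, possibly linearly many.

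First, we show that balanced parentheses of two types, some of them optional, require $n^{1-o(1)}$ queries to test when $\eps=2^{-(\log\log n)^{2+\delta}}$, for any constant $\delta>0$. So even $n^{0.99}\cdot\operatorname{poly}(1/\eps)$ queries do not suffice. The same bound holds for a deterministic CFL, and for quantum testers.

Second, for every small fixed $\eps$ and all large $n$, our language requires $F(\eps)\sqrt n$ queries, where $F$ grows faster than every quasipolynomial in $1/\eps$.

Third, estimating the distance to the ordinary Dyck language $D_2$ within $\pm\eps n$ requires $n^{1-o(1)}$ queries for the value of $\eps$ in our first result. Testing $D_2$ with that $\eps$ takes only $n^{2/5+o(1)}$ queries.

The proofs rest on a secret-sharing scheme on a tree that has short labels, constant relative distance, and a nearly linear privacy threshold.
\end{abstract}

\section{Introduction}\label{sec:intro}

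How much of a word must be read to tell whether it belongs to a fixed context-free language (CFL) or is far from it? In property testing \cite{RS96,GGR98}, a word of length $n$ is far from a language if at least $\eps n$ of its symbols must be changed to reach the language, and the cost of a tester is the number of positions it queries. Alon, Krivelevich, Newman, and Szegedy \cite{AKNS00} proved that this cost is independent of $n$ for regular languages. They also proved that it is $\Omega(\sqrt n)$ for the CFL of concatenations of two even palindromes.

Much of the later work concerns the Dyck languages $D_m$ of balanced parentheses of $m\ge2$ types. Parnas, Ron, and Rubinfeld \cite{PRR03} gave a sublinear tester for them. Fischer, Magniez, and Starikovskaya \cite{FMS18} reduced the cost to $n^{2/5+\delta}\cdot\operatorname{poly}(1/\eps)$ for each fixed $\delta>0$. The exponent $2/5$ was recently shown to be optimal by Jackman, Palit, and Raskhodnikova \cite{JPR26} and, independently, by Strauss \cite{Str26}. Throughout, the palindrome example has remained the hardest known CFL. The first open question of \cite{JPR26} is whether $O(\sqrt n)\cdot\operatorname{poly}(1/\eps)$ queries suffice for all CFLs, or whether some CFL has polynomially larger, and possibly linear, query complexity.

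We show that no bound of the form $n^{1-\Omega(1)}\cdot\operatorname{poly}(1/\eps)$ holds, even for deterministic CFLs.

\subsection{Our results}\label{sec:results}

Write the parentheses of $D_2$ as $a,\bar a$ and $b,\bar b$. Our hard language $\OD$ differs from $D_2$ in three ways: a closing $\bar b$ may stay unmatched, a new symbol $\star$ is an optional $a$, and a blank $\diamond$ is ignored. It is generated by the grammar
\[
 S\to\lambda\mid SS\mid aS\bar a\mid bS\bar b\mid \star S\bar a\mid \star\mid\bar b\mid\diamond ,
\]
where $\lambda$ is the empty word. Throughout the paper, fix an arbitrarily small constant $\delta\in(0,1/2)$ and let
\[
 \eps_n=2^{-(\log\log n)^{2+\delta}}.
\]

\begin{theorem}[Near-linear lower bound]\label{thm:main}
Every $\eps_n$-tester for $\OD$ makes $n^{1-o(1)}$ queries on inputs of length $n$. This holds for adaptive testers with two-sided error, and for quantum testers.
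\end{theorem}

The quantity $1/\eps_n$ is quasipolynomial in $\log n$. Hence Theorem~\ref{thm:main} rules out testers with $n^{1-\Omega(1)}f(\eps)$ queries for every $f$ that is polynomial or quasipolynomial in $1/\eps$.

\paragraph{Fixed distance parameter.}
In Theorem~\ref{thm:main}, the distance parameter tends to zero. One could still hope that $\sqrt n\cdot\operatorname{poly}(1/\eps)$ queries suffice once $n$ is large enough in terms of $\eps$. This also fails.

\begin{theorem}[Lower bound for fixed $\eps$]\label{thm:fixed}
For every sufficiently small constant $\eps>0$ and all sufficiently large $n$, every randomized $\eps$-tester for $\OD$ makes at least $F(\eps)\sqrt n$ queries, where
\[
 F(\eps)=2^{2^{(\log(1/\eps))^{1/2-\delta}}}.
\]
\end{theorem}

Theorem~\ref{thm:fixed} does not raise the exponent of $n$. We do not determine the worst-case exponent when $\eps$ is a constant and the dependence on it is unrestricted.

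\paragraph{Deterministic languages.}
The hardness does not depend on nondeterminism or ambiguity.

\begin{theorem}[Deterministic CFL lower bound]\label{thm:det}
Theorem~\ref{thm:main} also holds for a language recognized by a real-time deterministic pushdown automaton.
\end{theorem}

\paragraph{Distance to the Dyck languages.}
Our construction also applies to $D_m$ itself if we ask for distance approximation, or tolerant testing, in the sense of \cite{PRR06}.

\begin{theorem}[Dyck distance lower bound]\label{thm:dyck}
Let $m\ge2$ and let $n$ be even. Every randomized or quantum algorithm that estimates the Hamming distance from a word of length $n$ to $D_m$ within $\pm\eps_n n$, with probability at least $2/3$, makes $n^{1-o(1)}$ queries. The same holds for the edit distance to $D_m$.
\end{theorem}

By comparison, $D_m$ has an $\eps_n$-tester with $n^{2/5+o(1)}$ queries \cite{FMS18,Str26}.

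\subsection{Our techniques}\label{sec:techniques}

The lower bounds of \cite{AKNS00,PRR03,FMS18,JPR26,Str26} for palindromes and parentheses hide an alignment between two parts of the input. About $\sqrt n$ random queries hit any such alignment, so that approach cannot go much further. We instead construct a read-once formula that is hard to test, and then write it in parentheses.

\paragraph{The hard formula.}
Consider sharing a secret down a $k$-ary tree of height $H$, using polynomials of degree $\beta k$ as in Shamir's scheme \cite{Sha79}. Fewer than $(\beta k)^H$ leaves reveal nothing, and this is nearly all of the leaves, on a logarithmic scale, when $k$ is large. However, the sharings of two different secrets may differ on only a $(1-\beta)^H$ fraction of the leaves.

To stop this decay, we divide each label into layers. Layer $i$ of a node is passed to its children twice: it is \emph{shared} into layer $i-1$ and \emph{copied} into layer $i+c$. Follow the first layer in which two labelings differ along a random path. It usually moves down by one, and it never moves up by more than $c$. So it rarely leaves the top, and the distance stays constant. Privacy survives because a copy takes $c$ rounds of sharing to return to its original layer. Packed sharing \cite{FY92} keeps the labels short.

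\paragraph{Writing the formula in parentheses.}
A pushdown automaton cannot simply evaluate the formula. Its alphabet grows with $n$, and a value that passes through the finite control can be corrupted by changing a few symbols. We represent the value of a node by the \emph{number of stars that are used} in its subword, in units proportional to the size of its subtree. A simple gadget forces this number to be close to a prescribed set. Since the numbers add under concatenation, two such gadgets implement any gate, with the inputs and the output in separate digits as in reductions to \textsc{Subset Sum}. Cheating at a gate then costs as much, up to a constant, as changing all the inputs below it.

\paragraph{The other theorems.}
For Theorem~\ref{thm:fixed}, we hide each input of the formula behind a random shift, as in \cite{AKNS00}. For Theorem~\ref{thm:det}, the word tells the automaton which stars to use, and each instruction is the parity of a long random string. For Theorem~\ref{thm:dyck}, we replace pairs of stars by a short word that has two equally cheap repairs.

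\subsection{Related work}\label{sec:related}

\paragraph{Formulas and branching programs.}
Constant-width oblivious read-once branching programs define constant-query testable properties \cite{New02}, whereas read-twice programs need not \cite{FNS04}. The closest work to our formula lower bound is by Fischer, Goldhirsh, and Lachish \cite{FGL12}. They gave constant-query testers for Boolean read-once formulas of bounded arity. Over four letters, they proved an adaptive lower bound that is logarithmic in the height $d$ of the formula. Theorem~\ref{thm:formula} gives $2^{(1-o(1))d}$, over an alphabet of size quasipolynomial in $d$.

\paragraph{Related constructions.}
Linear codes with large distance and large dual distance are a standard source of testing lower bounds \cite{BHR05}. Andoni, Krauthgamer, and Onak \cite{AKO10} used a recursive construction with little loss of distance per level to prove subpolynomial query lower bounds for edit distance. Long runs of one symbol serve as weights in the conditional time lower bounds for Dyck edit distance in \cite{ABV18}.

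\subsection{Open questions}\label{sec:open}

\paragraph{Larger distance parameters.}
Does Theorem~\ref{thm:main} hold with $\eps=1/\operatorname{polylog}(n)$? By our reduction, it would suffice to prove Theorem~\ref{thm:formula} with an alphabet of size polynomial in $d$.

\paragraph{Linear languages.}
Our words branch at every scale. Does every linear language have a tester with $n^{1-\Omega(1)}\cdot\operatorname{poly}(1/\eps)$ queries?

\subsection{Organization}

Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:formula} constructs the hard formula. Section~\ref{sec:lb} encodes it in $\OD$ and proves Theorems~\ref{thm:main}--\ref{thm:dyck}. Appendix~\ref{sec:facts} states two standard facts.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. Let $[k]=\{1,\dots,k\}$ and $[K]_0=\{0,\dots,K-1\}$. A \emph{factor} of a word is a block of consecutive positions, and $\#_\sigma(X)$ counts the occurrences of the symbol $\sigma$ in $X$. We write $\dist(w,L)$ for the least Hamming distance from $w$ to a word of $L$ of the same length. The word $w$ is \emph{$\eps$-far} from $L$ if $\dist(w,L)\ge\eps|w|$. An \emph{$\eps$-tester} for $L$ accepts each word of $L$, and rejects each $\eps$-far word, with probability at least $2/3$.

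Two distributions on words of the same length \emph{agree below $T$} if their marginals coincide on every set of fewer than $T$ positions. Telling such distributions apart takes at least $T/2$ queries, even for a quantum algorithm (Fact~\ref{fact:agree}).

A word is in $\OD$ if and only if it can be turned into a word of $D_2$ by replacing each $\star$ with $a$ or $\lambda$, deleting every $\diamond$, and deleting some occurrences of $\bar b$. We bound distances to $\OD$ using partial parses.

\begin{definition}[Pairing, fault, load]
A \emph{pairing} of a word $w$ is a set of disjoint pairs of positions $p<q$ such that $w[p]w[q]\in\{a\bar a,\ \star\bar a,\ b\bar b\}$ and no two pairs satisfy $p<p'<q<q'$. A \emph{fault} is an unpaired occurrence of $a$, $\bar a$, or $b$. For a factor $X$, let $\load(X)$ be the number of paired stars in $X$, and let
\[
 \bal(X)=\#_a(X)+\load(X)-\#_{\bar a}(X).
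\]
\end{definition}

\begin{observation}\label{obs:dist}
Every word $w$ has a pairing with at most $2\,\dist(w,\OD)$ faults.
\end{observation}
\begin{proof}
A closest word of $\OD$ has a pairing without faults. Remove the pairs that contain a position where the two words differ. Each fault of the resulting pairing of $w$ is such a position or its former partner.
\end{proof}

\begin{observation}\label{obs:bal}
Let $X$ be the factor strictly between two paired positions. Then $\bal(X)$ is the number of unpaired $a$'s in $X$ minus the number of unpaired $\bar a$'s in $X$. A prefix $X'$ of $X$ with $f$ faults has $\bal(X')\ge-f$.
\end{observation}
\begin{proof}
Pairs do not cross. So every paired position of $X$ has its partner in $X$, and every paired $\bar a$ of $X'$ has its partner in $X'$.
\end{proof}

\section{A lower bound for read-once formulas}\label{sec:formula}

A \emph{formula of height $d$ over $[K]_0$} is a complete binary tree of height $d$ with a function $\phi_v\colon[K]_0^2\to[K]_0$ at each internal node $v$. An input $x\in[K]_0^{2^d}$ assigns values to the leaves, and the other nodes are evaluated from the bottom up. The formula \emph{accepts} $x$ if the root evaluates to $0$. This section is devoted to the following theorem.

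\begin{theorem}[Formula lower bound]\label{thm:formula}
For all sufficiently large $d$, there are $K=2^{O((\log d\,\log\log d)^2)}$, a formula $\Phi$ of height $d$ over $[K]_0$, and input distributions $\cX^+,\cX^-$ such that:
\begin{enumerate}
\item $\Phi$ accepts every $x$ in the support of $\cX^+$;
\item every $x$ in the support of $\cX^-$ is $\frac12$-far from the set of accepted inputs;
\item $\cX^+$ and $\cX^-$ agree below $T=2^{(1-o(1))d}$.
\end{enumerate}
\end{theorem}

\subsection{Layered sharing}

Let $r=\lceil\log d\rceil+1$, $c=\lceil\log r\rceil$, and $M=cr$. Let $k$ be the least power of two with $k\ge8cr$, and let $H=\lfloor d/\log k\rfloor$. Note that $2^r\ge2(H+1)$. Let $\F$ be the field with $2k$ elements, and fix distinct elements $p_1,\dots,p_k,\omega_1,\dots,\omega_r\in\F$.

\begin{definition}[Label, sharing, valid labeling]
A \emph{label} is a tuple $z=(z_0,\dots,z_{M-1})$ of \emph{layers} $z_i\in\F^{\ell_i}$, where $\ell_i=\lfloor i/c\rfloor+1\le r$. To share $z$, choose polynomials $f_1,\dots,f_{M-1}$ over $\F$ of degree less than $2r$ with
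\[
 \big(f_i(\omega_1),\dots,f_i(\omega_{\ell_i})\big)=z_i ,
\]
and let $f_M=0$. For $u\in[k]$, define the label $z^u$ by
\begin{equation}\label{eq:share}
 z^u_i=\big(f_{i+1}(p_u),\ z_{i-c}\big)\qquad(0\le i<M),
\end{equation}
where $z_{i-c}$ is omitted if $i<c$. The tuple $(z,z^1,\dots,z^k)$ is a \emph{sharing}. A labeling of a complete $k$-ary tree is \emph{valid} if the labels of each internal node and its children form a sharing.
\end{definition}

The vector in \eqref{eq:share} has length $\ell_i$, as required. Every label can be shared, and the valid labelings form a vector space. The labels $z^1,\dots,z^k$ determine $z$: they determine each $f_i$ because $k\ge2r$, and $z_0$ appears in their layer $c$.

\begin{lemma}[Distance]\label{lem:distance}
In a valid labeling of height $H$ whose root label has $z_0\ne0$, at least half of the leaves have nonzero labels.
\end{lemma}
\begin{proof}
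The \emph{rank} of a label is the index of its first nonzero layer, or $M$ if the label is zero. For $z$ of rank $i$, let $\psi(z)=2^{i/c}$. We claim that every sharing satisfies
\begin{equation}\label{eq:drift}
 \frac1k\sum_{u\in[k]}\psi(z^u)\le\psi(z)+1 .
\end{equation}
Layer $i$ is copied to layer $i+c$ whenever that layer exists, so every $z^u$ has rank at most $\min(i+c,M)$. This proves \eqref{eq:drift} for $i=0$ and $i=M$. If $0<i<M$, then $f_i\neq0$, so $f_i(p_u)\ne0$ for all but at most $2r$ children $u$. The children with $f_i(p_u)\ne0$ have rank at most $i-1$. Hence the average is at most
\[
 \psi(z)\Big(2^{-1/c}+\frac{2r}{k}\cdot2\Big)
 \le\psi(z)\Big(1-\frac1{2c}+\frac1{2c}\Big)=\psi(z).
\]
The root has $\psi=1$, so by \eqref{eq:drift} the average of $\psi$ over the leaves is at most $H+1$. The zero label has $\psi=2^r\ge2(H+1)$, so it appears on at most half of the leaves.
\end{proof}

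\begin{lemma}[Privacy]\label{lem:privacy}
Let $\gamma=r^{1/(c+1)}$, let $h\ge0$ and $i$ be integers, and let $z$ be a label with $z_j=0$ for all $j<i$. Let $Q$ be a set of fewer than $\gamma^{ch+i-M}$ leaves of the complete $k$-ary tree of height $h$. Then some valid labeling has root label $z$ and is zero on $Q$.
\end{lemma}
\begin{proof}
We use induction on $h$. If $i\ge M$, then $z=0$ and the zero labeling works. Assume $i<M$. If $h=0$, then $Q$ is empty and there is nothing to prove.

Let $h\ge1$. Call a child of the root \emph{heavy} if its subtree contains at least $\gamma^{c(h-1)+(i-1)-M}$ leaves of $Q$, and \emph{light} otherwise. Fewer than $\gamma^{c+1}=r$ children are heavy. Share $z$ as follows. If $z_j=0$, take $f_j=0$. Otherwise, choose $f_j$ to vanish at $p_u$ for every heavy child $u$. This is possible because it prescribes at most $2r$ values of $f_j$ in total.

By \eqref{eq:share}, a light child has zeros in all layers below $i-1$, so the induction hypothesis applies to it with $i-1$ in place of $i$. A heavy child has zeros in all layers below $i+c$. Its subtree contains at most $|Q|<\gamma^{c(h-1)+(i+c)-M}$ leaves of $Q$, so the hypothesis applies to it with $i+c$. Together, the labelings of the subtrees give the required labeling.
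\end{proof}

\subsection{From sharing to formulas}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Assume first that $d=H\log k$. Fix a label $z^*$ with $z^*_0\ne0$. Let $\cX^+$ and $\cX^-$ be the strings of leaf labels of a uniformly random valid labeling of height $H$ with root label $0$ and $z^*$, respectively.

Replace each internal node of the $k$-ary tree by a binary tree of height $\log k$. The value of an original node is a label or $\bot$. A new node lies above some consecutive children $u,\dots,u'$. Its value is either a tuple $(z^u,\dots,z^{u'})$ that occurs in these coordinates of a sharing, or $\bot$. A new node returns the concatenation of its inputs if that is such a tuple. An original internal node returns the unique $z$ that forms a sharing with its inputs, if there is one. In all other cases the output is $\bot$.

A sharing is determined by $z_0$ and $f_1,\dots,f_{M-1}$. So there are fewer than
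\[
 K=|\F|^{2rM}=2^{O(r^2\log^2r)}
\]
sharings. Number the values of each node by elements of $[K]_0$, with $0$ for the zero label and all spare numbers standing for $\bot$. The resulting formula accepts exactly the leaf strings of valid labelings with root label $0$. This proves item~1.

The difference of two valid labelings with root labels $z^*$ and $0$ is valid and has root label $z^*$. So item~2 follows from Lemma~\ref{lem:distance}.

Let $T=\gamma^{cH-M}$, and let $Q$ be a set of fewer than $T$ leaves. By Lemma~\ref{lem:privacy} with $i=0$, some valid labeling has root label $z^*$ and is zero on $Q$. Adding it is a bijection from the valid labelings with root label $0$ to those with root label $z^*$, and it preserves the labels on $Q$. Hence $\cX^+$ and $\cX^-$ agree below $T$. Since $\log k=\log r+O(\log\log r)$,
\[
 \log T=\frac{c}{c+1}\,(H-r)\log r=(1-o(1))\,d .
\]

If $d>H\log k$, replace each leaf by $2^{d-H\log k}$ copies, below gates that return the common value of their inputs, or $\bot$ if the inputs differ. This preserves all three items.
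\end{proof}

\section{Lower bounds for context-free languages}\label{sec:lb}

Sections~\ref{sec:check} and~\ref{sec:encoding} turn an input of an arbitrary formula into an instance of $\OD$. Each of the four remaining subsections proves one of the theorems of Section~\ref{sec:results}.

\subsection{Checking the load}\label{sec:check}

A word is \emph{$a$-balanced} if erasing all symbols other than $a$ and $\bar a$ leaves a balanced word. Under any pairing, an $a$-balanced factor $X$ has $\bal(X)=\load(X)$, and its prefixes have $\bal\ge0$.

A word $X$ \emph{yields} $t$ if it can be reduced to $a^t$ as follows: replace each $\star$ with $a$ or $\lambda$, delete every $\diamond$ and some occurrences of $\bar b$, and then repeatedly cancel factors $a\bar a$ and $b\bar b$. In that case $X\bar a^t\in\OD$. If $X$ yields $t$ and $X'$ yields $t'$, then $XX'$ yields $t+t'$.

\begin{definition}[Check]
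Let $X$ be an $a$-balanced word with $s$ stars. Let $S\subseteq\{0,\dots,s\}$, let $B\ge1$ be an integer, and let $N=s+B$. Define
\[
 \Chk_{B,S}(X)=a^N\,b^B\,a^B\,X\,\bar a^B\,(Y_0\bar a)(Y_1\bar a)\cdots(Y_{N-1}\bar a),
\]
where $Y_j=\bar b^B$ if $j\in S$, and $Y_j=\lambda$ otherwise.
\end{definition}

This word is $a$-balanced, has the same stars as $X$, and has length $|X|+2s+(|S|+5)B$.

\begin{lemma}[Check lemma]\label{lem:check}
Let $Z=\Chk_{B,S}(X)$.
\begin{enumerate}
\item If $X$ yields $t\in S$, then $Z$ yields $t$.
\item If $Z$ is a factor of a word with a pairing and contains fewer than $B$ faults, then $|\load(Z)-j|<B$ for some $j\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Reduce $X$ to $a^t$ and delete every $Y_j$ with $j\ne t$. What remains is $a^Nb^Ba^{B+t}\bar a^{B+t}\bar b^B\bar a^{N-t}$, which cancels to $a^t$.

(2) Some position $p$ of the run $b^B$ is paired, say with $q$. If $q$ were in $X$, the factor between $p$ and $q$ would have $\bal\ge B$. If $q$ were beyond $Z$, the part of $Z$ after $p$ would have $\bal=\load(X)-N\le-B$. Both cases contradict Observation~\ref{obs:bal}. So $q$ is in $Y_j$ for some $j\in S$. The factor between $p$ and $q$ then has $\bal=\load(Z)-j$, and Observation~\ref{obs:bal} gives the bound.
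\end{proof}

\subsection{The Encoding Lemma}\label{sec:encoding}

Fix a formula $\Phi$ of height $d\ge1$ over $[K]_0$ and an integer $B\ge1$. Let
\[
 g=2K,\qquad \theta=2^{-10},\qquad B_h=2^hB,\qquad U_h=16B_h,\qquad R_h=2g^4U_h .
\]
Let $v$ be a node at height $h$, where leaves have height $0$. Let $e(v)=2(h\bmod2)+1$ if $v$ is a right child, and $e(v)=2(h\bmod 2)$ otherwise. A node and its two children receive three different numbers in $\{0,1,2,3\}$. The value $z\in[K]_0$ at $v$ is represented by the load
\[
 \val_v(z)=U_h\big((h+1)g^4+z\,g^{e(v)}\big).
\]
Since $zg^{e(v)}<g^4/2$, we have
\begin{equation}\label{eq:range}
 B\le\val_v(z)\le(h+1)R_h-B .
\end{equation}
If $v$ has children $v_1,v_2$, define the \emph{correction}
\begin{align*}
 \kappa_v(z_1,z_2)&=\val_v(\phi_v(z_1,z_2))-\val_{v_1}(z_1)-\val_{v_2}(z_2)\\
 &=U_{h-1}\big(2g^4+2\phi_v(z_1,z_2)g^{e(v)}-z_1g^{e(v_1)}-z_2g^{e(v_2)}\big).
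\end{align*}
It lies in $[0,R_h]$. A value is \emph{attainable} at a node if the node takes it on some input. Let $C_v$ be the set of corrections $\kappa_v(z_1,z_2)$ with $z_1$ attainable at $v_1$ and $z_2$ attainable at $v_2$. Let $S_v=\{\val_v(z):z\in[K]_0\}$, except that $S_v=\{\val_v(0)\}$ at the root.

\begin{definition}[Leaf word]
A \emph{leaf word} for a leaf $v$ and a value $z$ is an $a$-balanced word with $R_0$ stars and length at most $5R_0$ that yields $\val_v(z)$. It is \emph{robust} if, whenever it is a factor of a word with a pairing and contains fewer than $\theta B$ faults, its load differs from $\val_v(z)$ by less than $3B$.
\end{definition}

\begin{definition}[Encoding]
Given an input $x$, let $W_v$ be a leaf word for $v$ and $x_v$ at each leaf $v$. For an internal node $v$ at height $h$ with children $v_1,v_2$, let
\[
 W_v=\Chk_{B_h,S_v}\big(W_{v_1}W_{v_2}Z_v\big),\qquad\text{where }Z_v=\Chk_{B_h,C_v}(\star^{R_h}).
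\]
An \emph{encoding} of $x$ is the word $W_{\mathrm{root}}\,\bar a^{\val_{\mathrm{root}}(0)}$, followed by any number of $\bar b$'s as padding.
\end{definition}

By induction, $W_v$ is $a$-balanced and has $(h+1)R_h$ stars, so by \eqref{eq:range} all checks are well defined. Only the leaf words depend on $x$.

\begin{lemma}[Encoding lemma]\label{lem:encoding}
Let $W$ be an encoding of $x$, and let $\Lambda=C_0K^4d^2$ for a suitable absolute constant $C_0$.
\begin{enumerate}
\item Without padding, $|W|\le\Lambda2^dB$.
\item If $\Phi$ accepts $x$, then $W\in\OD$.
\item If $x$ is $\frac12$-far from the accepted inputs and all leaf words are robust, then every pairing of $W$ has at least $\theta2^dB/4$ faults. In particular, $\dist(W,\OD)\ge\theta2^dB/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each of the $2^{d-h}$ nodes at height $h$ contributes $O(K^4dB_h)$ symbols. The final run of $\bar a$'s has length $O(K^4dB_d)$.

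(2) Let $z_v$ be the value of $v$ on $x$. We show by induction that $W_v$ yields $\val_v(z_v)$. This holds at the leaves. At an internal node, $Z_v$ yields $\kappa_v(z_{v_1},z_{v_2})$ by Lemma~\ref{lem:check}. So $W_{v_1}W_{v_2}Z_v$ yields $\val_v(z_v)\in S_v$, and hence so does $W_v$. The root has value $0$, so $W\in\OD$.

(3) Suppose that a pairing has fewer than $\theta2^dB/4$ faults. Call a node $v$ at height $h$ \emph{good} if $W_v$ contains fewer than $\theta B_h/2$ faults, and \emph{bad} otherwise. The root is good. Let $V$ be the set of nodes all of whose proper ancestors are good.

For $v\in V$ at height $h$, the factor $W_v$ contains fewer than $\theta B_h$ faults. By Lemma~\ref{lem:check} or by robustness, we can fix $y_v\in[K]_0$ with
\begin{equation}\label{eq:read}
 |\load(W_v)-\val_v(y_v)|<3B_h ,
\end{equation}
where $y_v=0$ at the root and $y_v=x_v$ at a leaf.

Consider a good internal node $v\in V$. Its children $v_1,v_2$ are in $V$. By Lemma~\ref{lem:check}, there are attainable $z_1,z_2$ with $|\load(Z_v)-\kappa_v(z_1,z_2)|<B_h$. The load of $W_v$ is the sum of the loads of $W_{v_1}$, $W_{v_2}$, and $Z_v$. So \eqref{eq:read} gives
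\[
 \big|\val_v(y_v)-\val_{v_1}(y_{v_1})-\val_{v_2}(y_{v_2})-\kappa_v(z_1,z_2)\big|
 <4B_h+6B_{h-1}<U_{h-1}.
\]
The left side is a multiple of $U_{h-1}$, so it is zero. That is,
\[
 2y_v\,g^{e(v)}+z_1g^{e(v_1)}+z_2g^{e(v_2)}
 =2\phi_v(z_1,z_2)\,g^{e(v)}+y_{v_1}g^{e(v_1)}+y_{v_2}g^{e(v_2)} .
\]
The three exponents are distinct and all coefficients lie in $[g]_0$, so the coefficients agree. Therefore $y_{v_1}$ and $y_{v_2}$ are attainable, and $y_v=\phi_v(y_{v_1},y_{v_2})$.

The bad nodes of $V$ have disjoint subtrees, and each has at least $\theta B/2$ faults per leaf of its subtree. So fewer than $2^d/2$ leaves lie in these subtrees. Each bad $v\in V$ is a child of a good node of $V$, so $y_v$ is attainable. Change $x$ in the subtree of $v$ so that $v$ evaluates to $y_v$. After these changes, every $v\in V$ evaluates to $y_v$, by induction on its height. The root then evaluates to $0$, which contradicts the assumption on $x$. The bound on the distance follows from Observation~\ref{obs:dist}.
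\end{proof}

From now on, $\Phi$, $K$, $T$, and $\cX^\pm$ are those of Theorem~\ref{thm:formula}. Thus
\begin{equation}\label{eq:blowup}
 \Lambda=\Lambda(d)=2^{O((\log d\,\log\log d)^2)} .
\end{equation}

\subsection{The near-linear lower bound}\label{sec:main}

Given $n$, let $B=1$ and let $d$ be the largest integer with $14\Lambda(d)2^d\le n$. The factor $14$ leaves room for Sections~\ref{sec:det} and~\ref{sec:dyck}. We have $d\le\log n$ and $2^d>n/(28\Lambda(d+1))$, so \eqref{eq:blowup} gives
\begin{equation}\label{eq:params}
 T=n^{1-o(1)}\qquad\text{and}\qquad \eps_nn=o(2^d).
\end{equation}
The \emph{plain encoding} $W(x)$ uses the leaf words
\[
 W_v=\Chk_{1,\{\val_v(x_v)\}}(\star^{R_0}).
\]
By Lemma~\ref{lem:check}, these are robust leaf words. The number of occurrences of each symbol in $W_v$ does not depend on $x_v$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pad $W(x)$ to length $n$. By Lemma~\ref{lem:encoding} and \eqref{eq:params}, it is in $\OD$ for $x\sim\cX^+$, and it is $\eps_n$-far from $\OD$ for $x\sim\cX^-$ and large $n$. Each position of $W(x)$ depends on at most one fixed coordinate of $x$. So the two distributions of $W(x)$ agree below $T$. By Fact~\ref{fact:agree}, a tester makes at least $T/2$ queries.
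\end{proof}

\subsection{The lower bound for a fixed distance parameter}\label{sec:fixed}

Here $d$ depends only on $\eps$, and $B$ grows with $n$. We use random leaf words whose values take about $\sqrt B$ queries to read.

\begin{definition}[Hidden leaf word]
Given a leaf $v$ and a value $z$, choose a uniform \emph{shift} $\sigma\in[B]_0$ and independent uniform bits $\xi_1,\dots,\xi_{R_0+B}$. Let $s=\val_v(z)-\sigma$, so that $0\le s\le R_0-B$ by \eqref{eq:range}. For $i\in[B]$, let $\alpha_i=b$ if $\xi_{s+i}=1$, and $\alpha_i=\diamond$ otherwise. For $j\in[R_0+B]$, let $\beta_j=\bar b$ if $\xi_j=1$, and $\beta_j=\diamond$ otherwise. The \emph{hidden leaf word} is
\[
 \star^B\,a^{R_0}\,(\alpha_Ba)\cdots(\alpha_1a)\ \star^{R_0-B}\ (\bar a\beta_1)\cdots(\bar a\beta_{R_0+B}).
\]
The \emph{hidden encoding} of $x$ uses independent hidden leaf words at all leaves.
\end{definition}

\begin{lemma}\label{lem:robust}
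A hidden leaf word is always a leaf word for $v$ and $z$. It is robust with probability at least $1-R_0e^{-B/10}$.
\end{lemma}
\begin{proof}
The word is $a$-balanced, has $R_0$ stars, and has length $4R_0+4B\le5R_0$. Use $\sigma$ stars of the first run and $s$ stars of the second, and delete each $\beta_j$ with $j\notin[s+1,s+B]$. Then every $\alpha_i=b$ cancels against $\beta_{s+i}$, and $a^{\sigma+s}$ remains. So the word yields $\val_v(z)$.

An \emph{alignment} is a function $\Delta\colon\{0,\dots,B\}\to\mathbb Z$ such that
\[
 0\le\Delta(0)\le R_0-B,\qquad \sum_{i\in[B]}|\Delta(i)-\Delta(i-1)|\le\theta B,
\]
and $i+\Delta(i)\in[R_0+B]$ for all $i\in[B]$. An index $i\in[B]$ is a \emph{miss} of $\Delta$ if $\xi_{s+i}=1$ and $\xi_{i+\Delta(i)}=0$.

\emph{From pairings to alignments.} Consider a pairing with fewer than $\theta B$ faults in the leaf word, and let $t$ be the load of the second run of stars. The part of the leaf word after $\alpha_i$ has $\bal=i+t-R_0-B\le-B$. By Observation~\ref{obs:bal}, every paired $\alpha_i$ is therefore paired with some $\beta_j$. List these pairs as $(i_1,j_1),(i_2,j_2),\dots$ with $i_1<i_2<\cdots$.

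The factor inside the $l$-th pair has $\bal=t-(j_l-i_l)$, and these factors are nested. By Observation~\ref{obs:bal}, the sequence $t,\ j_1-i_1,\ j_2-i_2,\dots$ has total variation at most the number of faults. Let $\Delta(i)=j_l-i_l$ for the largest $l$ with $i_l\le i$, and let $\Delta(i)=t$ if there is no such $l$. Then $\Delta$ is an alignment with $\Delta(0)=t$. Each of its misses is an unpaired $b$, so it has fewer than $\theta B$ misses.

If $|t-s|<2B$, then the load of the whole leaf word differs from $s+\sigma$ by less than $3B$. So the word is robust unless some alignment with $|\Delta(0)-s|\ge2B$ has fewer than $\theta B$ misses.

\emph{The union bound.} Fix $\sigma$ and an alignment with $|\Delta(0)-s|\ge2B$. No index $i+\Delta(i)$ lies in $[s+1,s+B]$. As $i$ runs over $[B]$, this index moves from $1+\Delta(1)$ to $B+\Delta(B)$, and an increase of $\Delta$ by $j$ skips $j$ integers. The number of distinct indices is thus at least $B$ minus the total decrease of $\Delta$, which is at least $0.99B$. Choosing one $i$ for each distinct index gives between $0.99B$ and $B$ independent trials, each a miss with probability $1/4$. By Fact~\ref{fact:hoeffding}, there are fewer than $\theta B$ misses with probability at most $e^{-2(0.24)^2B}\le e^{-0.11B}$.

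The increments of an alignment are described by a multiset of at most $f=\lfloor\theta B\rfloor$ of the $2B$ signed unit vectors. So the number of alignments is at most
\[
 R_0\binom{2B+f}{f}\le R_0(3e/\theta)^{\theta B}\le R_0e^{0.01B}.
\]
Multiplying the two bounds proves the lemma.
\end{proof}

\begin{lemma}\label{lem:simulate}
If a randomized algorithm makes $q\le T\sqrt B/30$ queries, then its acceptance probabilities on the hidden encodings of $x\sim\cX^+$ and of $x\sim\cX^-$ differ by at most $1/10$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic and repeats no query. We simulate it using query access to $x$. All symbols other than the $\alpha_i$ and $\beta_j$ are known in advance.

The simulator chooses the shifts $\sigma_v$ of all leaves. A leaf $v$ becomes \emph{exposed} once the algorithm has queried symbols $\alpha_i$ and $\beta_j$ of its leaf word with $j-i\equiv-\sigma_v\pmod B$. Until then, the simulator answers queries to these symbols using fresh uniform bits. Before answering the query that exposes $v$, it reads $x_v$ and samples the bits $\xi_j$ that are not yet determined. Since $\val_v(x_v)$ is a multiple of $B$, we have $s\equiv-\sigma_v\pmod B$. So all queries to $v$ before its exposure refer to different bits $\xi_j$, whatever $x_v$ is. The simulation is therefore exact.

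Fix $x$, and consider a query to an unexposed leaf $v$ that has received $p<\sqrt B/2$ earlier queries. So far $\sigma_v$ has been used only to test for exposure. Conditioned on the execution so far, it is uniform over the residues not yet excluded, and at most $p^2<B/4$ residues are excluded. The new query thus exposes $v$ with probability at most $p/(3B/4)\le1/\sqrt B$. In addition, at most $2q/\sqrt B$ leaves ever receive $\sqrt B/2$ or more queries. So the expected number of exposed leaves is at most $3q/\sqrt B\le T/10$.

Let the simulator stop and reject just before its number of queries to $x$ would reach $T$. By Markov's inequality, this lowers its acceptance probability by at most $1/10$ under each distribution. By Fact~\ref{fact:agree}, it now accepts $\cX^+$ and $\cX^-$ with the same probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $d=\lceil3\log F(\eps)\rceil$. By \eqref{eq:blowup}, $\log\Lambda=o(\log(1/\eps))$ as $\eps\to0$, so $\theta/(16\Lambda)\ge\eps$ for small $\eps$. For large $n$, let $B=\lfloor n/(\Lambda2^d)\rfloor\ge n/(2\Lambda2^d)$, and pad the hidden encoding to length $n$.

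For $x\sim\cX^+$, the encoding is in $\OD$. For $x\sim\cX^-$, Lemmas~\ref{lem:encoding} and~\ref{lem:robust} show that its distance to $\OD$ is at least $\theta2^dB/8\ge\eps n$, except with probability $2^dR_0e^{-B/10}$. This probability tends to $0$ as $n\to\infty$. So the acceptance probabilities of a tester on the two distributions differ by more than $1/10$. By Lemma~\ref{lem:simulate}, its number of queries exceeds
\[
 \frac{T\sqrt B}{30}\ge\frac{T\sqrt n}{30\sqrt{2\Lambda2^d}}=2^{d/2-o(d)}\sqrt n\ge2^{d/3}\sqrt n\ge F(\eps)\sqrt n .\qedhere
\]
\end{proof}

\subsection{Implications for deterministic languages}\label{sec:det}

Add a symbol $\sharp$ to the alphabet. Let $\OD^\sharp$ be the language of the following real-time deterministic pushdown automaton, which has a switch that is initially off.
\begin{itemize}
\item On $a$ or $b$, it pushes the symbol. On $\star$, it pushes $a$ if the switch is on.
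\item On $\bar a$, it pops if the top of the stack is $a$, and rejects otherwise.
\item On $\bar b$, it pops if the top of the stack is $b$, and does nothing otherwise.
\item On $\sharp$, it flips the switch. On $\diamond$, it does nothing.
\end{itemize}
It accepts if the stack is empty at the end of the input.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Use the parameters and the plain encoding of Section~\ref{sec:main}. Each node $v$ at height $h$ contributes one run $\star^{R_h}$. Let $t_v=\val_v(x_v)$ if $v$ is a leaf. Otherwise, let $t_v=\kappa_v(z_1,z_2)$, where $z_1,z_2$ are the values of its children on $x$. In both cases, $t_v$ is a multiple of $2^h$ and depends only on the $2^h$ leaves in the subtree of $v$.

Cut the run into blocks $\star^{2^h}$, and replace each block by $\pi\,\star^{2^h}\pi'$ with \emph{advice strings} $\pi,\pi'\in\{\sharp,\diamond\}^{2^h}$. In the first $t_v/2^h$ blocks, both strings have an odd number of $\sharp$'s. In the other blocks, both have an even number. Subject to this, all advice strings are uniform and independent. The length at most triples. Pad the result with $\bar b$'s to length $n$, and call it $W^\sharp$.

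\emph{Completeness.} Let $x\sim\cX^+$. The automaton pushes exactly $t_v$ stars of the run of $v$. Consider a check whose inner word has the net effect of pushing $a^t$, with $t\in S$. When the automaton reads $Y_j$ with $j\ne t$, the top of the stack is $a$, so it ignores $Y_j$. When it reads $Y_t$, it pops $b^B$. Hence it carries out the reduction in the proof of Lemma~\ref{lem:encoding}(2), and accepts.

\emph{Soundness.} Let $x\sim\cX^-$. The pushes and pops of an accepting run define a pairing without faults. As in Observation~\ref{obs:dist}, the word $W^\sharp$ then has a pairing with at most $2\,\dist(W^\sharp,\OD^\sharp)$ faults. Advice symbols are never paired, so this is also a pairing of the plain encoding. By Lemma~\ref{lem:encoding} and \eqref{eq:params}, $W^\sharp$ is $\eps_n$-far from $\OD^\sharp$.

\emph{Indistinguishability.} Let $Q$ be a set of fewer than $T$ positions. Let $Q'$ contain each leaf whose word, including its advice, meets $Q$. Add to $Q'$ the leaves below each internal node that has an advice string contained in $Q$. Then $|Q'|\le|Q|$. Any proper subset of an advice string is uniformly distributed. So the distribution of $W^\sharp$ on $Q$ depends on $x$ only through its restriction to $Q'$. Thus the two distributions of $W^\sharp$ agree below $T$, and Fact~\ref{fact:agree} applies.
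\end{proof}

\subsection{Implications for Dyck languages}\label{sec:dyck}

For a word $u$ over $\{a,\bar a,b,\bar b\}$, let $\del(u)$ be the least number of unpaired positions in a pairing of $u$. We again use the parameters of Section~\ref{sec:main}. The plain encoding has no blanks, and its runs of stars have even length. Obtain $u(x)$ from it by cutting these runs into pairs $\star\star$ and replacing each pair by the \emph{gadget}
\[
 a^5\,b\,aa\,\bar b\,\bar a^5 .
\]
Choose the padding so that $|u(x)|=n/2$. Let $G$ be the number of gadgets, and let $\tau=\#_{\bar b}(u(x))-\#_b(u(x))+2G$. This number does not depend on $x$.

\begin{lemma}\label{lem:gadget}
For $x\sim\cX^+$ we have $\del(u(x))\le\tau$. For $x\sim\cX^-$ we have $\del(u(x))\ge\tau+\theta2^d/56$.
\end{lemma}
\begin{proof}
In a pairing of $u(x)$, give cost $1$ to each unpaired $a$ or $\bar a$, and cost $2$ to each unpaired $b$. The unpaired $\bar b$'s outnumber the unpaired $b$'s by exactly $\#_{\bar b}-\#_b$. So the number of unpaired positions is $\tau+E$, where $E$ is the total cost minus $2G$.

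A gadget cancels to $aa$ after deleting its $b$ and $\bar b$. It cancels to $\lambda$ after deleting its two middle $a$'s. Both options cost $2$. For $x\sim\cX^+$, the reduction in Lemma~\ref{lem:encoding}(2) uses an even number of stars from each run. The gadgets can imitate it, which gives $E=0$.

Now let $x\sim\cX^-$ and fix any pairing. Every gadget costs at least $2$. This is clear if its $b$ is unpaired. If its $b$ is paired with its $\bar b$, the middle $a$'s are unpaired. If its $b$ is paired beyond the gadget, at least three of its $\bar a$'s are unpaired.

Call a gadget \emph{tight} if it costs exactly $2$. A tight gadget is in one of the first two cases, and its first five and last five symbols are all paired. None of its closing symbols is paired to the left of the gadget, because such a pair would enclose five paired $a$'s and at most four $\bar a$'s. So either no symbol of a tight gadget is paired outside it, or exactly two $a$'s are.

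Identify those two $a$'s, when present, with the two stars that the gadget replaced. Discard all pairs inside gadgets and all pairs that meet a gadget that is not tight. This leaves a pairing of the plain encoding. Each of its faults either had cost at least $1$ outside the gadgets, or was the partner of one of the $14$ symbols of a gadget of cost at least $3$. So there are at most $14E$ faults. By Lemma~\ref{lem:encoding}, $14E\ge\theta2^d/4$.
\end{proof}

\begin{lemma}\label{lem:double}
Let $u^{(2)}$ be obtained from $u$ by doubling every symbol, and let $m\ge2$. The Hamming distance and the edit distance from $u^{(2)}$ to $D_m$ both equal $\del(u)$.
\end{lemma}
\begin{proof}
Take an optimal pairing of $u$. One substitution turns each doubled unpaired symbol into $a\bar a$ or $b\bar b$, and the result is in $D_2$. So both distances are at most $\del(u)$.

Conversely, suppose that $j$ insertions, deletions, and substitutions turn $u^{(2)}$ into a word of $D_m$. Its matched parentheses with both ends unedited give a pairing of $u^{(2)}$ with at most $2j$ unpaired positions, and so with at least $|u|-j$ pairs. Merging the two copies of each position gives a bipartite multigraph of maximum degree at most $2$ on the positions of $u$. This graph is a union of paths and even cycles, so it has a matching containing at least half of its edges. That matching is a pairing of $u$ with at most $j$ unpaired positions.
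\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyck}]
The word $u(x)^{(2)}$ has length $n$, and each of its positions depends on at most one fixed coordinate of $x$. So its distributions under $\cX^+$ and $\cX^-$ agree below $T$. By Lemmas~\ref{lem:gadget} and~\ref{lem:double}, its distance to $D_m$ is at most $\tau$ in the first case and at least $\tau+\theta2^d/56$ in the second. By \eqref{eq:params}, an estimate within $\pm\eps_nn$ separates the two cases for large $n$. By Fact~\ref{fact:agree}, this takes at least $T/2=n^{1-o(1)}$ queries.
\end{proof}

\appendix
\section{Standard facts}\label{sec:facts}

\begin{fact}\label{fact:agree}
Suppose that two distributions agree below $T$. A randomized algorithm that makes fewer than $T$ queries accepts both with the same probability. So does a quantum algorithm that makes fewer than $T/2$ queries.
\end{fact}
\begin{proof}
The acceptance probability of a randomized $q$-query algorithm is a linear combination of functions of at most $q$ input positions, one for each accepting path of each of its decision trees. That of a quantum $q$-query algorithm is a linear combination of functions of at most $2q$ input positions \cite{BBCMW01}. Each such function has the same expectation under both distributions.
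\end{proof}

\begin{fact}[Hoeffding's inequality \cite{Hoe63}]\label{fact:hoeffding}
If $X$ is a sum of at most $B$ independent random variables with values in $[0,1]$, then $\Pr[X\le\mathbb E[X]-t]\le e^{-2t^2/B}$ for all $t>0$.
\end{fact}

\end{document}
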